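\documentclass[11pt]{article}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Uniqueness and extremality of Gibbs measures for gradient models with non-convex potential}
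\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $\R^m$-valued gradient fields on $\Z^d$, $d\geq2$, with a non-convex interaction of finite range. For scalar fields with uniformly convex potential, Funaki and Spohn proved that every tilt is attained by exactly one tempered ergodic Gibbs measure. We prove the same statement for non-convex potentials at low temperature, near every tilt that is non-degenerately stable at zero temperature. This solves a problem raised by Adams, Buchholz, Koteck\'y and M\"uller in the regime of their convexity theorem, including their frame-indifferent models of nonlinear elasticity. The measure is tail trivial, and it is the limit of the torus measures along all side lengths.

The proof runs Hilger's infinite-volume renormalisation group flow from general polymer activities. This shows that the pressure is smooth in every local direction, at temperatures that do not depend on the direction.
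\end{abstract}

\section{Introduction}

In a gradient model the energy of a field $\varphi:\Z^d\to\R^m$ depends only on its increments. For $m=1$ the field describes an interface, and for $m=d$ it describes the positions of the atoms of a crystal. The simplest example is the formal Hamiltonian
$$
H(\varphi)=\sum_{x}\sum_{i=1}^d W(\nabla_i\varphi(x)),\qquad \nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x).
$$
The pure phases at inverse temperature $\beta$ are the ergodic Gibbs measures for $\nabla\varphi$. Each of them has a \emph{tilt} (or \emph{deformation}) $F=\E\nabla\varphi(0)$. We ask whether a given tilt belongs to a pure phase, and to only one.

\medskip
For scalar fields and uniformly convex $W$ the answer is yes, by the theorem of Funaki and Spohn \cite{FS97}. Sheffield \cite{She05} treats much more general convex potentials. The first proof couples Langevin dynamics and the second swaps clusters. Both rest on convexity.

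Without convexity the statement can fail: Biskup and Koteck\'y \cite{BK07} found a potential with two ergodic Gibbs measures of tilt zero. Uniqueness is known for a class of non-convex potentials at high temperature, where a partial integration restores convexity \cite{CD12,DNV19}. Recently Buchholz, Cotar and Schweiger \cite{BCS26}, extending \cite{BS11}, treated even potentials with $W'(s)\geq\alpha s$ for $s\geq0$ and bounded $W''$. They show that ergodic Gibbs measures of tilt zero exist at every temperature and scale to a Gaussian free field. Uniqueness is false in their class, and they describe already the existence of an ergodic measure with a prescribed non-zero tilt as an open problem for non-convex potentials.

\medskip
Low temperatures have been studied with the renormalisation group. Strict convexity of the free energy at small tilt is proved in \cite{AKM16}. In \cite{ABKM} it is extended to vector fields, finite-range potentials and nonlinear elasticity, together with a Gaussian scaling limit on tori of side $L^N$. Hilger \cite{Hil20a} constructed a flow in infinite volume, following \cite{BS15}, and so removed the subsequences from these results. The asymptotics of the gradient covariance is found in \cite{Hil20b}, and Adams and Koller \cite{AK} identify the scaling limit of subsequential limits of the scalar torus measures. All these results concern the torus measures and their limits. They do not say that the limits are ergodic, nor that there are no other phases. In \cite[Section~2.1]{ABKM} the analogue of the Funaki--Spohn theorem is singled out as a long-term objective.

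\medskip
We prove this analogue under the hypotheses of the convexity theorem of \cite{ABKM}, with no further growth or symmetry assumption. We also show that the unique phase is extremal among all Gibbs measures, and that it describes the local statistics under affine Dirichlet boundary conditions.

\medskip
The idea we take from \cite{Hil20a} is that the renormalisation maps of different tori agree on small polymers, so that one trajectory, tuned once, serves all tori. We apply it to an initial activity which contains, besides the potential, all translates of an arbitrary local observable. The range of the observable then restricts its own coupling constant, but not the temperature. Hence the pressure is differentiable in all local directions at once. The estimates for a single step are quoted from \cite{ABKM}.

For bounded spins it is classical that such differentiability implies uniqueness of the shift-invariant Gibbs measure \cite[Chapter~16]{Geo}. We prove a version at fixed tilt for unbounded gradients. It uses gluing and cut-off arguments in the spirit of \cite{FS97,She05,KL14}, adapted to potentials that may grow faster than exponentially. Extremality follows from uniqueness for two copies of the field; for this use of two copies compare \cite[Chapter~8]{She05}.

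\paragraph{Structure of the paper}
Section~\ref{sec:setting} states the main results (Theorems~\ref{thm:main}, \ref{thm:props} and \ref{thm:elast}). It derives them from a representation of a perturbed partition function (Theorem~\ref{thm:key}) and two propositions on the pressure. Section~\ref{sec:RG} proves the representation, and Section~\ref{sec:bc} proves the two propositions.

\paragraph{Notations}
\begin{itemize}
\item $\Lambda_n=\{1,\dots,n\}^d$ and $\T_n=(\Z/n\Z)^d$. Fields on $\T_n$ are identified with periodic fields on $\Z^d$.
\item Lattice distances and diameters refer to the maximum norm.
\item $\nu(f)$ is the integral of $f$ with respect to $\nu$.
\item Constants $C,c>0$ may change from one occurrence to the next. They never depend on the volume.
\end{itemize}

\section{Setting and results}\label{sec:setting}

\subsection{Gradient models and their Gibbs measures}

Fix $d\geq2$, $m\geq1$ and $R_0\geq1$, and put $A=\{0,\dots,R_0\}^d$. Fix a set of multi-indices $\{e_1,\dots,e_d\}\subset\mathcal I\subset A\setminus\{0\}$. The extended gradient
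$$
D\varphi(x)=(\nabla^\alpha\varphi(x))_{\alpha\in\mathcal I}\in\cG=(\R^m)^{\mathcal I}
$$
is a linear function of the increments of $\varphi$ in $x+A$. A matrix $F\in\R^{m\times d}$ is identified with the field $x\mapsto Fx$, whose extended gradient is a constant $\bar F\in\cG$. The potential satisfies
\begin{equation}\label{eq:star}\tag{$\star$}
\cU\in C^5(\cG),\quad \liminf_{|z|\to\infty}\frac{\cU(z)}{|z|^2}>0,\quad
\lim_{t\to\infty}t^{-2}\ln\Big(1+\sup_{|z|\leq t}\sum_{3\leq|\alpha|\leq5}|\partial^\alpha\cU(z)|\Big)=0.
\end{equation}

Let $\Omega$ be the space of fields $\varphi:\Z^d\to\R^m$ modulo constants, with the topology of pointwise convergence of $\nabla\varphi$. For finite $\Lambda\subset\Z^d$ put $\bar\Lambda=\Lambda-A$ and $H_\Lambda(\varphi)=\sum_{x\in\bar\Lambda}\cU(D\varphi(x))$. The Gibbs distribution with boundary condition $\psi$ is
$$
\gamma_\Lambda^\psi(\de\varphi)=\frac1{Z_\Lambda(\psi)}e^{-\beta H_\Lambda(\varphi)}\prod_{x\in\Lambda}\de\varphi(x)\prod_{x\notin\Lambda}\delta_{\psi(x)}(\de\varphi(x)).
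$$
It defines a probability kernel on $\Omega$. A probability measure $\nu$ on $\Omega$ is a \emph{Gibbs measure} if $\nu=\int\gamma^\psi_\Lambda\,\nu(\de\psi)$ for all finite $\Lambda$.

A shift-invariant measure $\nu$ is \emph{tempered} if there is a convex non-decreasing function $\Phi$ on $[0,\infty)$ with
\begin{equation}\label{eq:tempered}
|\cU(z)|+|z|^2\leq\Phi(|z|)\ \text{ for all }z,\qquad \nu\big(\Phi(\lambda|\nabla\varphi(0)|)\big)<\infty\ \text{ for all }\lambda>0.
\end{equation}
Its tilt is $G_\nu=\nu(\nabla\varphi(0))$. If $\cU(z)\leq C(1+|z|^r)$, a finite $r$-th moment implies \eqref{eq:tempered}. For $r=2$ this is the notion used in \cite{FS97}.

We use two standard facts, see \cite[Chapters~7 and 14]{Geo} and \cite[Chapter~3]{She05}. Almost every ergodic component of a shift-invariant Gibbs measure is a Gibbs measure. The conditional law of a Gibbs measure given the tail $\sigma$-algebra $\mathfrak T=\bigcap_n\sigma(\nabla\varphi(x):|x|>n)$ is almost surely a Gibbs measure. Note also that almost every ergodic component of a tempered measure is tempered.

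The \emph{torus measure} $\gamma_n^F$ is the law on $\Omega$ of $F+\varphi$, where $\varphi:\T_n\to\R^m$, taken modulo constants, has density proportional to $\exp(-\beta\sum_{x\in\T_n}\cU(\bar F+D\varphi(x)))$.

An \emph{observable} $O$ is a bounded continuous function of the increments along the edges of some cube $S\ni0$. It is \emph{smooth} if it has bounded derivatives of all orders. We write $O_x(\varphi)=O(\varphi(\cdot+x))$. Smooth observables determine probability measures on $\Omega$.

\subsection{Main results}

\begin{defn}
A deformation $F_0$ is \emph{stable} if there is $\omega>0$ such that
$$
\cU(\bar F_0+z)-\cU(\bar F_0)-D\cU(\bar F_0)z\geq\omega|z|^2\quad\text{for all }z\in\cG.
$$
\end{defn}

The hypotheses of the convexity theorems in \cite{ABKM,Hil20a} amount to \eqref{eq:star} and stability of $F_0=0$. They allow any number of local wells. For the double well $W(s)=(s^2-1)^2$, the stable tilts $u\in\R^d$ are those with $|u_i|>1$ for all $i$.

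\begin{thm}[Existence and uniqueness]\label{thm:main}
Let $\cU$ satisfy \eqref{eq:star} and let $\mathfrak D$ be a compact set of stable deformations. There are $\delta>0$ and $\beta_0$ such that, whenever $\beta\geq\beta_0$ and $\dist(F,\mathfrak D)<\delta$, there is exactly one tempered ergodic Gibbs measure $\gamma^F_\infty$ with tilt $F$. Moreover, $\gamma_n^F\to\gamma^F_\infty$ weakly as $n\to\infty$.
\end{thm}

\begin{thm}[Properties of the phase]\label{thm:props}
The constants $\delta$ and $\beta_0$ can be chosen so that the following holds as well, for every smooth observable $O$.
\begin{enumerate}
\item[(i)] $\gamma_\infty^F$ is trivial on $\mathfrak T$. Hence it is mixing, and extremal among all Gibbs measures.
\item[(ii)] With affine Dirichlet boundary condition,
$$
\lim_{n\to\infty}n^{-d}\sum_{x\in\Lambda_n}\big|\gamma_{\Lambda_n}^F(O_x)-\gamma^F_\infty(O)\big|^2=0.
$$
\item[(iii)] The map $F\mapsto\gamma_\infty^F(O)$ is $C^2$.
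\item[(iv)] There is an odd integer $L\geq3$ such that $|\gamma^F_{n}(O)-\gamma_\infty^F(O)|\leq C(O,F,\beta)\,n^{-d/2}$ for all $n=L^N$.
\end{enumerate}
\end{thm}

In elasticity the reference configuration is not stable in the above sense, because rotating it costs no energy. The results hold nevertheless.

\begin{thm}[Nonlinear elasticity]\label{thm:elast}
Let $m=d$ and $\mathcal I=A\setminus\{0\}$. Suppose that $\cU\geq0$ satisfies \eqref{eq:star} and that
\begin{itemize}
\item $\cU(Rz)=\cU(z)$ for all $R\in\SO(d)$, and $\cU$ vanishes exactly on $\{\bar R:R\in\SO(d)\}$;
\item the kernel of $D^2\cU(\overline{\Id})$ is $\{\bar Y:Y^T=-Y\}$;
\item $\liminf_{|z|\to\infty}\cU(z)/|z|^d>0$.
\end{itemize}
Then the conclusions of Theorems~\ref{thm:main} and \ref{thm:props} hold with $\mathfrak D=\SO(d)$.
\end{thm}

\begin{remark}
Results on limit points of the torus measures, such as the scaling limit in \cite{AK}, now hold for every tempered ergodic Gibbs measure of the given tilt, under the hypotheses of both papers. We make no claim about Gibbs measures that are not shift-invariant, or about deformations away from $\mathfrak D$.
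\end{remark}

\subsection{Key theorem and proofs of the main results}

By compactness it suffices to prove Theorems~\ref{thm:main} and \ref{thm:props} for $\mathfrak D=\{F_0\}$. Subtracting $F_0$ from the field, we may take $F_0=0$. Subtracting an affine function from $\cU$ changes neither $\gamma_\Lambda^\psi$ nor $\gamma_n^F$. Both operations preserve temperedness. Except in the proof of Theorem~\ref{thm:elast}, we therefore assume
\begin{equation}\label{eq:normal}
\cU(0)=0,\qquad D\cU(0)=0,\qquad \cU(z)\geq\omega|z|^2.
\end{equation}
Integrating the last condition in \eqref{eq:star} gives
\begin{equation}\label{eq:subg}
\cU(z)+|D\cU(z)|\leq C_\sigma e^{\sigma|z|^2}\quad\text{for every }\sigma>0.
\end{equation}

\subsubsection{The pressure}

For $G\in\R^{m\times d}$ and an observable $O$ put $V_x(\varphi)=\beta\,\cU(\bar G+D\varphi(x))-O_x(G+\varphi)$. For $1\leq M\leq\infty$ define
\begin{align*}
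Z_n(G,O)&=\int_{\{\varphi:\T_n\to\R^m,\ \varphi(0)\in[0,1)^m\}}e^{-\sum_{x\in\T_n}V_x(\varphi)}\,\de\varphi,\\
Z_n^M(G,O)&=\int_{\{\varphi:\Lambda_n\to\R^m,\ |\varphi|_\infty\leq M\}}e^{-\sum_{x\in\bar\Lambda_n}V_x(\varphi)}\,\de\varphi,
\end{align*}
where in the second line $\varphi=0$ outside $\Lambda_n$. Let $p_n=n^{-d}\ln Z_n$ and $p_n^M=n^{-d}\ln Z_n^M$. The next two propositions hold for all $\beta>0$ and all deformations. They are proved in Section~\ref{sec:bc}.

\begin{prop}[Thermodynamic limit]\label{prop:limit}
The limit $p(G,O)=\lim_np_n(G,O)$ exists and is finite, and
$$
p(G,O)=\lim_n p_n^\infty(G,O)=\sup_{M<\infty}\liminf_np_n^M(G,O).
$$
Moreover, $\sup_n\gamma_n^G(|\nabla\varphi(0)|^2)<\infty$ and
\begin{equation}\label{eq:coercive}
p(G,0)\leq-\beta\omega|G|^2+\tfrac m2\ln\tfrac{\pi}{\beta\omega}.
\end{equation}
\end{prop}

\begin{prop}[Variational inequalities]\label{prop:var}
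\leavevmode
\begin{enumerate}
\item[(a)] If $\nu$ is a tempered ergodic Gibbs measure with tilt $G$, then $p(G,O)\geq p(G,0)+\nu(O)$ for every observable $O$.
\item[(b)] Suppose that $\gamma_n^F$ converges weakly to a tempered measure $\gamma$. Then $\gamma$ is a shift-invariant Gibbs measure with tilt $F$, and its ergodic decomposition $\gamma=\int\nu\,\Pi(\de\nu)$ satisfies $\int p(G_\nu,0)\,\Pi(\de\nu)\geq p(F,0)$.
\end{enumerate}
\end{prop}

\subsubsection{Reformulation of $Z_n(F,tO)$}

Let $\cQ(z)=D^2\cU(0)(z,z)\geq2\omega|z|^2$. For $\zeta\in(0,1)$ let $\mathbf E_\zeta$ be the space of $\cK\in C^3(\cG)$ with finite norm
$$
\|\cK\|_\zeta=\sup_z\ e^{-\frac12(1-\zeta)\cQ(z)}\sum_{|\alpha|\leq3}\frac{|\partial^\alpha\cK(z)|}{\alpha!}.
$$
For a cube $S\ni0$ let $\mathbf J_S$ be the space of $C^3$ functions $J$ of the edge variables of $S$ with finite norm $\|J\|_S=\sup\sum_{|\alpha|\leq3}|\partial^\alpha J|/\alpha!$.

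Let $L$ be odd and $T_N=\T_{L^N}$. Let $\mu^0$ be the Gaussian measure on fields on $T_N$ modulo constants with density proportional to $\exp(-\frac12\sum_x\cQ(D\varphi(x)))$. Put
$$
\cZ_N(\cK,J)=\int\prod_{x\in T_N}\big(1+\cK(D\varphi(x))\big)\big(1+J_x(\varphi)\big)\,\mu^0(\de\varphi).
$$
Rescale the field by $\sqrt\beta$ and use $\sum_xD\varphi(x)=0$. For $n=L^N$ this gives
\begin{equation}\label{eq:reform}
Z_n(F,tO)=c_n\,\beta^{-m(n^d-1)/2}\,e^{-\beta n^d\cU(\bar F)}\,\cZ_N(\cK_F,J_{F,t}),
\end{equation}
where $c_n$ depends only on $n$ and $\cQ$, and
\begin{align*}
\cK_F(z)&=\exp\Big(-\beta\big[\cU(\bar F+\beta^{-1/2}z)-\cU(\bar F)-\beta^{-1/2}D\cU(\bar F)z\big]+\tfrac12\cQ(z)\Big)-1,\\
J_{F,t}(\varphi)&=\exp\big(tO(F+\beta^{-1/2}\varphi)\big)-1.
\end{align*}
If $O$ is smooth, then so is $(F,t)\mapsto J_{F,t}\in\mathbf J_S$, and $J_{F,0}=0$. For $\cK_F$ we quote \cite[Proposition~2.4]{ABKM}, restated in \cite[Lemma~2.6]{Hil20a}.

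\begin{lemma}\label{lem:mayer}
There are $\zeta\in(0,\frac12)$, $\delta_0>0$ and $C$ such that for all $\beta\geq1$ and $\delta\leq\delta_0$ the map $F\mapsto\cK_F$ is $C^2$ from $\{|F|<\delta\}$ to $\mathbf E_{2\zeta}$, its first two derivatives are bounded by $C$, and $\|\cK_F\|_{2\zeta}\leq C(\delta+\beta^{-1/2})$.
\end{lemma}

\subsubsection{Representation of $\cZ_N(\cK,J)$ and conclusions}

\begin{thm}[Representation of the perturbed partition function]\label{thm:key}
Let $\zeta\in(0,1)$ and let $L$ be odd and sufficiently large. There are $\epsilon_0>0$ and $C$ such that for every cube $S\ni0$ there is a smooth real function $P_S$ on
$$
\big\{(\cK,J)\in\mathbf E_\zeta\times\mathbf J_S:\ \|\cK\|_\zeta<\epsilon_0,\ \|J\|_S<\epsilon_0^{|S|}\big\}
$$
with the following property. On this set $\cZ_N>0$ and
$$
\big|\ln\cZ_N(\cK,J)-L^{Nd}P_S(\cK,J)\big|\leq C\quad\text{for all }N\geq1.
$$
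The function $P=P_S(\cdot,0)$ does not depend on $S$. It is bounded, and so are its first two derivatives.
\end{thm}

The point is that the condition on $\cK$ does not involve $S$. If one absorbed $J$ into the potential and applied \cite{ABKM} or \cite{Hil20a} with a larger range, the threshold for $\beta$ would depend on the observable.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\zeta$ from Lemma~\ref{lem:mayer}, and then $L$ and $\epsilon_0$ from Theorem~\ref{thm:key}. Since $\|\cdot\|_\zeta\leq\|\cdot\|_{2\zeta}$, there are $\delta_1\leq\delta_0$ and $\beta_1$ such that
$$
\|\cK_F\|_\zeta<\epsilon_0\quad\text{and}\quad D^2\cU(\bar F)(z,z)\geq\omega|z|^2\qquad\text{for }|F|<\delta_1,\ \beta\geq\beta_1.
$$
We work in this range.

\emph{Step 1: Convergence.} Let $O$ be smooth. By \eqref{eq:reform} and Theorem~\ref{thm:key}, for small $|t|$ and $n=L^N$,
\begin{equation}\label{eq:pt}
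\big|p_n(F,tO)-p_n(F,0)-P_S(\cK_F,J_{F,t})+P(\cK_F)\big|\leq Cn^{-d}.
\end{equation}
Thus $t\mapsto p(F,tO)$ is smooth near $0$. For every $n$ the function $t\mapsto p_n(F,tO)$ is convex, with derivative $\gamma_n^F(O)$ at $0$. These functions converge by Proposition~\ref{prop:limit}, so their derivatives at $0$ converge too. The second moment bound makes the measures $\gamma_n^F$ tight. They therefore converge weakly to a measure $\gamma$, and
\begin{equation}\label{eq:deriv}
\gamma(O)=\partial_tp(F,tO)\big|_{t=0}=D_JP_S(\cK_F,0)\big[O(F+\beta^{-1/2}\,\cdot\,)\big].
\end{equation}

\emph{Step 2: $\gamma$ is tempered.} Let $\chi\in C_c^\infty(\cG;[0,1])$ equal $1$ near $0$. For $r\geq1$ put
$$
g_r(z)=\chi(z/r)e^{\zeta\cQ(z)/4},\qquad O^r(\varphi)=g_r\big(\sqrt\beta\,(D\varphi(0)-\bar F)\big).
$$
Inserting $tO^r$ in \eqref{eq:reform} amounts to taking $J=0$ and replacing $\cK_F$ by $(1+\cK_F)e^{tg_r}-1$. The latter is a smooth curve in $\mathbf E_\zeta$. Hence $\gamma(O^r)=DP(\cK_F)[(1+\cK_F)g_r]$. As $\cK_F\in\mathbf E_{2\zeta}$, the norm $\|(1+\cK_F)g_r\|_\zeta$ is bounded uniformly in $r$. Fatou's lemma gives $\gamma(e^{c|\nabla\varphi(0)|^2})<\infty$ for some $c>0$. By \eqref{eq:subg}, condition \eqref{eq:tempered} then holds with $\Phi(t)=t^2+\int_0^{t+1}\sup_{|z|\leq s}\cU(z)\,\de s$.

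\emph{Step 3: Uniqueness.} Let $\nu$ be a tempered ergodic Gibbs measure with tilt $F$. Proposition~\ref{prop:var}(a) gives $p(F,tO)\geq p(F,0)+t\nu(O)$ for both signs of $t$. By \eqref{eq:deriv}, $\nu(O)=\gamma(O)$ for all smooth $O$. Thus $\nu=\gamma$.

\emph{Step 4: Ergodicity.} In this step constants do not depend on $\beta$ or $\delta$. Put $w(G)=-p(G,0)-\frac m2\ln\beta$. By \eqref{eq:coercive}, $w(G)\geq\beta\omega|G|^2-C$ for all $G$. By \eqref{eq:reform}, for $|G|<\delta_1$,
$$
w(G)=\beta\,\cU(\bar G)-P(\cK_G)+c_*,
$$
where $c_*$ depends only on $\cQ$. The function $G\mapsto P(\cK_G)$ is bounded in $C^2$ uniformly in $\beta$. So $w$ is strictly convex on $\{|G|<\delta_1\}$ for large $\beta$. If $|F|<\delta\leq\delta_1\leq|G|$, then
$$
w(F)+Dw(F)(G-F)\leq C(\beta\delta^2+1)+C(\beta\delta+1)|G|.
$$
If $\delta$ is small enough compared with $\omega\delta_1$ and $\beta$ is large, the right-hand side is strictly smaller than $\beta\omega|G|^2-C$ for all $|G|\geq\delta_1$. For such $\delta$ and $\beta$, and for $|F|<\delta$, we have shown that
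\begin{equation}\label{eq:support}
w(G)>w(F)+Dw(F)(G-F)\quad\text{for all }G\neq F.
\end{equation}
By Proposition~\ref{prop:var}(b), $\int G_\nu\,\Pi(\de\nu)=F$ and $\int w(G_\nu)\,\Pi(\de\nu)\leq w(F)$. In view of \eqref{eq:support}, $G_\nu=F$ for $\Pi$-almost every $\nu$. By Step 3 almost every ergodic component of $\gamma$ equals $\gamma$. Hence $\gamma_\infty^F=\gamma$ is a tempered ergodic Gibbs measure with tilt $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:props}]
The potential $\cU(z)+\cU(z')$ for fields with $2m$ components satisfies \eqref{eq:star} and \eqref{eq:normal}. Decrease $\delta$ and increase $\beta_0$ so that the previous proof also applies to this doubled model at the deformation $(F,F)$. Its torus measures are $\gamma_n^F\otimes\gamma_n^F$, so its unique phase is $\gamma\otimes\gamma$, where $\gamma=\gamma_\infty^F$.

(i) The measure
$$
\hat\gamma=\int\gamma(\,\cdot\mid\mathfrak T)\otimes\gamma(\,\cdot\mid\mathfrak T)\,\de\gamma
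$$
is a shift-invariant Gibbs measure of the doubled model. Both of its marginals are $\gamma$. So it is tempered, and the spatial averages of its gradient converge almost surely to $(F,F)$. Almost all its ergodic components therefore have tilt $(F,F)$, and uniqueness gives $\hat\gamma=\gamma\otimes\gamma$. Testing with $O\otimes O$ yields $\gamma(\gamma(O\mid\mathfrak T)^2)=\gamma(O)^2$. Thus $\gamma(O\mid\mathfrak T)$ is almost surely constant for every observable, and $\mathfrak T$ is trivial. Mixing and extremality follow, see \cite[Section~7.1]{Geo}.

(ii) The convex functions $t\mapsto p_n^\infty(F,tO)$ also converge to $p(F,tO)$. As in Step 1, it follows that $n^{-d}\sum_{x\in\Lambda_n}\gamma^F_{\Lambda_n}(O_x)\to\gamma(O)$. The same statement for the doubled model and $O\otimes O$ reads $n^{-d}\sum_{x\in\Lambda_n}\gamma^F_{\Lambda_n}(O_x)^2\to\gamma(O)^2$. Now expand the square.

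(iii) This follows from \eqref{eq:deriv} and Lemma~\ref{lem:mayer}.

(iv) By convexity, $\gamma_n^F(O)$ lies between the difference quotients of $s\mapsto p_n(F,sO)$ over $[-t,0]$ and $[0,t]$. By \eqref{eq:pt}, both differ from $\gamma(O)$ by at most $C(t+n^{-d}/t)$. For large $n$ take $t=n^{-d/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:elast}]
We add a discrete null Lagrangian, as in \cite{CDKM06,ABKM}. Let $I\varphi$ be the multilinear interpolation of $\varphi$, and define a polynomial $\cN$ of degree $d$ on $\cG$ by
$$
\cN(D\varphi(0))=\int_{[0,1]^d}\det\nabla I\varphi.
$$
The integral of a Jacobian determinant is unchanged by compactly supported or periodic Lipschitz perturbations. Hence $\cU+a\cN$ and $\cU$ have the same kernels $\gamma_\Lambda^\psi$ and the same torus measures. As $|\cN|\leq C(1+\cU)$, for small $a>0$ they have the same tempered measures, and $\cU+a\cN$ satisfies \eqref{eq:star}.

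We claim that $\Id$ is stable for $\cU+a\cN$ if $a>0$ is small. Put
$$
\cN_0(z)=\cN(\overline\Id+z)-1-D\cN(\overline\Id)z,\qquad \cU_a(z)=\cU(\overline\Id+z)+a\cN_0(z).
$$
Since $\cN(\bar F)=\det F$, every $R\in\SO(d)$ satisfies
\begin{equation}\label{eq:rot}
\cN_0(\bar R-\overline\Id)=d-\tr R=\tfrac12|R-\Id|^2.
\end{equation}
Taking $R=e^{sY}$ with $Y$ skew shows that $D^2\cN_0(0)$ is positive definite on the kernel of $D^2\cU(\overline\Id)$. So $D^2\cU_{a_0}(0)$ is positive definite for some $a_0>0$, and $\cU_{a_0}(z)\geq c|z|^2$ on a ball $\{|z|\leq r\}$. Because $\cU\geq0$, for $a\leq a_0$ we get $\cU_a(z)\geq(a/a_0)c|z|^2$ on the same ball.

By \eqref{eq:rot}, $\cN_0\geq c$ on a bounded open neighbourhood of the zeros of $\cU(\overline\Id+\cdot)$ in $\{|z|\geq r\}$. On the rest of $\{|z|\geq r\}$ we have $\cU(\overline\Id+z)\geq c(1+|z|^d)$ and $|\cN_0(z)|\leq C(1+|z|^d)$. Hence $\cU_a(z)\geq\omega|z|^2$ everywhere for some $\omega>0$ once $a$ is small, as claimed.

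Theorems~\ref{thm:main} and \ref{thm:props} now apply for $|F-\Id|<\delta$. The symmetries $\varphi\mapsto R\varphi$ carry the conclusions to all $F$ with $\dist(F,\SO(d))<\delta$.
\end{proof}

\section{Renormalisation group analysis}\label{sec:RG}

We first state what we need from \cite{ABKM} and \cite{Hil20a}. We then construct the infinite-volume flow for general initial activities and deduce Theorem~\ref{thm:key}.

\subsection{Finite-volume flow and single step estimates}

Let $q$ be a small symmetric operator on $\R^{m\times d}$. Let $\mu^q$ be the Gaussian measure on fields on $T_N$ modulo constants with density
$$
\frac1{Z_N^{(q)}}\exp\Big(-\frac12\sum_x\big[\cQ(D\varphi(x))-\nabla\varphi(x)\cdot q\nabla\varphi(x)\big]\Big).
$$
The finite-range decomposition of \cite{Buc18} writes it as a convolution $\mu_1^q*\dots*\mu^q_{N+1}$ of centred, translation invariant Gaussian measures.

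A \emph{$k$-block} is a cube of side $L^k$ centred in $L^k\Z^d$. A \emph{$k$-polymer} $X$ is a union of $k$-blocks, whose number is denoted by $|X|_k$. Connectedness of polymers refers to steps of length one in the maximum norm. Put $R_1=\max\{R_0,2\lfloor d/2\rfloor+3\}$ and $b=2^d+R_1$. Each polymer has a small neighbourhood $X^*\supset X$. For $k=0$ it is $X+[-R_1,R_1]^d$, and for $k\geq1$ it lies within distance $bL^{k-1}$ of $X$.

An \emph{activity} $K$ at scale $k$ assigns to each non-empty connected $k$-polymer $X$ a $C^3$ function $K(X,\varphi)$ of the increments of $\varphi$ in $X^*$, invariantly under translations by $L^k\Z^d$. It is extended to all polymers as a product over connected components, with $K(\emptyset)=1$. Let $M_k^N$ be the Banach space of activities on $T_N$ with the norm
$$
\|K\|_k=\sup_{X}\Theta^{|X|_k}\sup_\varphi\frac{|K(X)|_{k,X,T_\varphi}}{w_k^X(\varphi)}
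$$
of \cite{ABKM}; see also \cite[Section~3.1.2]{Hil20a}, where $\Theta$ is called $A$. Here $|\cdot|_{k,X,T_\varphi}$ is a norm of the third-order Taylor polynomial, depending on a parameter $h$, and $w_k^X$ is a large-field weight.

A \emph{relevant Hamiltonian} has the form
$$
H(X,\varphi)=\sum_{x\in X}\Big(e(H)+\sum_{1\leq|\alpha|\leq\lfloor d/2\rfloor+1}l_\alpha(H)\cdot\nabla^\alpha\varphi(x)+\tfrac12\nabla\varphi(x)\cdot q(H)\nabla\varphi(x)\Big).
$$
These form a finite-dimensional space. Its norm $\|H\|_{k,0}$ at scale $k$ does not depend on $N$, and $L^{kd}|e(H)|+\|q(H)\|\leq C\|H\|_{k,0}$. We write
$$
(e^{-H}\circ K)(\varphi)=\sum_Xe^{-H(T_N\setminus X,\varphi)}K(X,\varphi),
$$
where the sum is over all $k$-polymers in $T_N$.

We need the norm explicitly only at scale $0$. Regard the increments along edges as independent variables $\eta$. Fix linear expressions $D\eta(x)$ and $\nabla^\alpha\eta(x)$, translates of those for $x=0$, which give $D\varphi(x)$ and $\nabla^\alpha\varphi(x)$ when $\eta$ consists of the increments of $\varphi$. For $|\alpha|\leq\lfloor d/2\rfloor+1$ they can be chosen to use only edges in $\{x\}^*$. For a function $f$ of $\eta$ put
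$$
|f|_\eta=\sum_{|\alpha|\leq3}\frac{h^{|\alpha|}}{\alpha!}|\partial^\alpha f(\eta)|,\qquad\text{so that}\quad|fg|_\eta\leq|f|_\eta|g|_\eta.
$$
Given $c_0>0$, define
$$
v^X(\eta)=\exp\Big(\frac{1-\zeta}2\sum_{x\in X}\cQ(D\eta(x))\Big),\qquad
\tilde v^X(\eta)=\exp\Big(c_0\sum_{x\in X}\sum_{1\leq|\alpha|\leq\lfloor d/2\rfloor+1}|\nabla^\alpha\eta(x)|^2\Big).
$$

\begin{prop}[Single step, \cite{ABKM}]\label{prop:step}
Let $\zeta\in(0,1)$ and let $L$ be odd and sufficiently large. There are $h,\Theta\geq1$ and $\rho,\kappa,c_0>0$ such that the following holds for $\|q\|<\kappa$, with bounds uniform in $q$, $N$ and $0\leq k\leq N-1$.
\begin{enumerate}
\item[(a)] For $\|H\|_{k,0},\|K\|_k<\rho$ there are a relevant Hamiltonian $H_+=\mathbf A_k^qH+\mathbf B_k^qK$ and an activity $K_+=\mathbf S_k(H,K,q)\in M_{k+1}^N$ such that
$$
\int(e^{-H}\circ K)(\varphi+\xi)\,\mu^q_{k+1}(\de\xi)=(e^{-H_+}\circ K_+)(\varphi).
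$$
\item[(b)] The map $\mathbf S_k$ is smooth in $(H,K,q)$, and the linear operators $\mathbf A_k^q$, $\mathbf B_k^q$ are smooth in $q$. They are bounded, and so are their derivatives of each order. Furthermore $\mathbf S_k(0,0,q)=0$, $D_H\mathbf S_k(0,0,q)=0$, and
$$
\|D_K\mathbf S_k(0,0,q)\|\leq\tfrac38,\qquad\|(\mathbf A_k^q)^{-1}\|\leq\tfrac34,\qquad\|\mathbf B_k^q\|\leq\tfrac13.
$$
\item[(c)] $\mu_{N+1}^q(|\nabla\varphi(0)|^2)\leq CL^{-Nd}$, and $|\mu^q_{N+1}(K(T_N))|\leq C\|K\|_N$ for $K\in M_N^N$.
\item[(d)] If a scale $0$ activity is given by functions $K(X,\eta)$ of the edge variables in $X^*$, then
$$
\|K\|_0\leq\sup_{X,\eta}\Theta^{|X|}\frac{|K(X)|_\eta}{v^X(\eta)\tilde v^X(\eta)}.
$$
\end{enumerate}
\end{prop}

Part (a) is the defining property of the map in \cite[Section~6]{ABKM}. Part (b) is \cite[Theorems~6.7 and 6.8]{ABKM}, restated in \cite[Propositions~3.11 and 3.13]{Hil20a}. The operator $\mathbf A_k^q$ itself is bounded because it only shifts $e(H)$ by at most $CL^{-kd}\|q(H)\|$. Part (c) consists of the last-scale cases of the kernel bound in \cite{Buc18} and of the integration property of the weights in \cite[Section~7]{ABKM}; see \cite[Proposition~3.1 and Lemma~3.4]{Hil20a}. Part (d) is read off from the definitions: test functions of norm one have increments at most $h$ in $X^*$, and $w_0^X\geq v^X\tilde v^X$. Note that (a) and (b) hold for all small activities, and not only for those of product form.

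The second input is locality, see \cite[Remark~3.3, Section~3.1.3 and Proposition~3.8]{Hil20a}.

\begin{prop}[Locality]\label{prop:local}
The functional $K_+(U)$ is computed, by a formula that does not depend on $N$, from $H$, from the $K(X)$ with $X\subset U^*$, and from the law under $\mu^q_{k+1}$ of the increments in the sets $X^*$. Likewise $H_+$ is computed from $H$ and the value of $K$ on one block. For $k+1<N$, the law under $\mu^q_{k+1}$ of the increments in a cube of diameter at most $L^N/4$ is the same on $T_N$ and on all $T_{N'}$ with $N'\geq N$.
\end{prop}

\subsection{Infinite-volume flow}

We use the compatibility condition of \cite{BS15,Hil20a}, with a margin around the polymer. We keep the whole compatible family and take the supremum of its norms. In this way the finite-volume estimates are obtained together with the infinite-volume flow. Assume $L\geq4(2b+1)$.

\begin{defn}
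A connected $k$-polymer $X\subset\Z^d$ is \emph{$N$-small} if $\diam X+2bL^k\leq L^N/4$. In this case $X^*$ embeds in $T_N$. A family $(K^N)_N$ of activities is \emph{compatible} if $K^N(X)=K^{N'}(X)$ whenever $X$ is $N$-small and $N'\geq N$. We denote by $\mathbf M_k$ the space of compatible families $K=(K^N)_{N\geq k+1}$, $K^N\in M_k^N$, with $\|K\|_k=\sup_N\|K^N\|_k<\infty$.
\end{defn}

Convergence in norm implies pointwise convergence, so $\mathbf M_k$ is a Banach space.

\begin{lemma}\label{lem:family}
Let $K\in\mathbf M_k$. Then $\mathbf A_k^qH$ and $\mathbf B^q_kK^N$ do not depend on $N\geq k+2$. For $\|H\|_{k,0},\|K\|_k<\rho$, the family $(\mathbf S_k(H,K^N,q))_{N\geq k+2}$ belongs to $\mathbf M_{k+1}$. The resulting maps on families satisfy Proposition~\ref{prop:step}(b).
\end{lemma}

\begin{proof}
A $k$-block is $N$-small for $N\geq k+1$, so the first claim follows from Proposition~\ref{prop:local}. Let $U$ be an $N$-small $(k+1)$-polymer. Every connected $k$-polymer $X\subset U^*$ satisfies
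$$
\diam X+2bL^k\leq\diam U+4bL^k\leq L^N/4.
$$
So $X$ is $N$-small, and all the sets $X^*$ lie in one cube of diameter at most $L^N/4$. By Proposition~\ref{prop:local}, $K_+(U)$ is the same on $T_N$ and on all larger tori. Finally, the bounds on the derivatives of each order are uniform in $N$. By Taylor's formula the maps on families are therefore smooth for the supremum norm, with the same bounds.
\end{proof}

Let $\mathbf F$ be the Banach space of compatible families $K=(K^N)_{N\geq1}$ of scale $0$ activities, given as $C^3$ functions of the edge variables in $X^*$, with finite norm
$$
\|K\|_{\mathbf F}=\sup_{N,X,\eta}(2\Theta)^{|X|}\frac{|K^N(X)|_\eta}{v^X(\eta)}.
$$

We use the following observation twice. Consider a bounded map from a ball of a complex Banach space into the complexification of a space with such a weighted supremum norm. If each of the scalar functions $\partial^\alpha K^N(X,\eta)$ depends holomorphically on the argument, then the map is smooth. Indeed, Cauchy's estimates on a smaller ball bound the derivatives of every order in the weighted norm.

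\begin{lemma}\label{lem:initial}
The map $(K,H)\mapsto e^{-H}K$, where $(e^{-H}K)^N(X)=e^{-H(X)}K^N(X)$, is smooth near $(0,0)$ as a map from pairs of $K\in\mathbf F$ and relevant Hamiltonians $H$ to $\mathbf M_0$.
\end{lemma}

\begin{proof}
If $H$ has sufficiently small complex coefficients, then
$$
\big|e^{-H(\{x\})}\big|_\eta\leq e^{|H(\{x\})|_\eta}\leq2\tilde v^{\{x\}}(\eta).
$$
So for $e^{-H}K$ the right-hand side in Proposition~\ref{prop:step}(d) is at most $\|K\|_{\mathbf F}$. Compatibility is preserved, and the observation above applies.
\end{proof}

\begin{prop}[Existence of the global flow]\label{prop:flow}
There is $\epsilon_1>0$ such that for every $K\in\mathbf F$ with $\|K\|_{\mathbf F}<\epsilon_1$ there are relevant Hamiltonians $H_k$ and families $K_k\in\mathbf M_k$, $k\geq0$, with the following properties. With $q=q(H_0)$,
$$
K_0=e^{-H_0}K,\qquad H_{k+1}=\mathbf A_k^qH_k+\mathbf B_k^qK_k,\qquad K_{k+1}=\mathbf S_k(H_k,K_k,q).
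$$
Moreover $\|H_k\|_{k,0}+\|K_k\|_k\leq C2^{-k}\|K\|_{\mathbf F}$, and $H_0$ depends smoothly on $K$.
\end{prop}

\begin{proof}
We follow the stable manifold argument of \cite{ABKM,Hil20a}. Let $\mathbf Y$ be the Banach space of sequences $Y=((H_k)_{k\geq0},(K_k)_{k\geq1})$ with norm
$$
\|Y\|=\max\Big\{\sup_{k\geq0}2^k\|H_k\|_{k,0},\ \sup_{k\geq1}2^k\|K_k\|_k\Big\}.
$$
For small $K$ and $Y$ put $q=q(H_0)$ and $K_0=e^{-H_0}K$. Define $\mathcal T(K,Y)=\tilde Y$ by
$$
\tilde H_k=(\mathbf A_k^q)^{-1}(H_{k+1}-\mathbf B_k^qK_k),\qquad\tilde K_{k+1}=\mathbf S_k(H_k,K_k,q),\qquad k\geq0.
$$
The flow equations are equivalent to $\mathcal T(K,Y)=Y$.

The rescaled maps $(H,K',q)\mapsto2^{k+1}\mathbf S_k(2^{-k}H,2^{-k}K',q)$ have derivatives of each order bounded uniformly in $k$. For derivatives involving $H$ or $K'$ this is immediate from Lemma~\ref{lem:family}. For derivatives in $q$ alone it follows from $\mathbf S_k(0,0,q)=0$ and the mean value theorem. The maps defining $\tilde H_k$ are linear in $(H_{k+1},K_k)$ and uniformly smooth in $q$. Together with Lemma~\ref{lem:initial}, this shows that $\mathcal T$ is smooth near the origin of $\mathbf F\times\mathbf Y$.

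We have $\mathcal T(0,0)=0$. At the origin, the dependence of $q$ and $K_0$ on $H_0$ does not contribute to $D_Y\mathcal T$. Therefore
$$
\|D_Y\mathcal T(0,0)\|\leq\max\big\{\tfrac34\big(\tfrac12+\tfrac13\big),\ 2\cdot\tfrac38\big\}=\tfrac34.
$$
The implicit function theorem gives a smooth fixed point map $K\mapsto Y(K)$ near $0$, with $Y(0)=0$. After decreasing $\epsilon_1$ we have $\|Y(K)\|\leq C\|K\|_{\mathbf F}$.
\end{proof}

\subsection{Back to finite volume and proof of Theorem~\ref{thm:key}}

For $K\in\mathbf F$ put $\hat\cZ_N(K)=\int\sum_{X\subset T_N}K^N(X,\varphi)\,\mu^0(\de\varphi)$.

\begin{prop}\label{prop:pressure}
There are $\epsilon_2>0$ and a smooth function $\hat P$ on $\{\|K\|_{\mathbf F}<\epsilon_2\}$ such that on this ball $\hat\cZ_N>0$ and $|\ln\hat\cZ_N-L^{Nd}\hat P|\leq C$ for all $N\geq1$.
\end{prop}

\begin{proof}
Take the flow of Proposition~\ref{prop:flow}, and write $e_0=e(H_0)$, $q=q(H_0)$ and $n=L^N$. We have $e^{-H_0}\circ K_0^N=e^{-H_0(T_N)}\sum_XK^N(X)$, and the linear terms of $H_0$ sum to zero on the torus. Thus
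$$
\hat\cZ_N(K)=e^{n^de_0}\frac{Z_N^{(q)}}{Z_N^{(0)}}\int e^{-H_0}\circ K_0^N\,\de\mu^q.
$$
By Lemma~\ref{lem:family}, the first $N-1$ steps on $T_N$ lead to $(H_{N-1},K^N_{N-1})$. One further step on $T_N$ gives a pair $(H',K')$ with $\|H'\|_{N,0}+\|K'\|_N\leq C2^{-N}\|K\|_{\mathbf F}$. There is only one $N$-block, so
$$
\int e^{-H_0}\circ K_0^N\,\de\mu^q=\int\big(e^{-H'(T_N)}+K'(T_N)\big)\,\de\mu^q_{N+1}.
$$
Let $\Xi=\sum_x|\nabla\varphi(x)|^2$. Then $|H'(T_N)|\leq C\|H'\|_{N,0}(1+\Xi)$, and $\mu_{N+1}^q(\Xi)\leq C$ by Proposition~\ref{prop:step}(c). A non-negative quadratic form $\Xi$ of a centred Gaussian vector satisfies $\E e^{s\Xi}\leq(1-2s\E\Xi)^{-1/2}$ for $0\leq2s\E\Xi<1$. Using (c) also for $K'$, we see that the last integral lies in $[\frac12,\frac32]$ if $\epsilon_2$ is small.

It remains to treat the Gaussian factor. Let $\hat a^q(\theta)$ be the Fourier symbol of the quadratic form defining $\mu^q$. It is a smooth Hermitian matrix function, comparable to $|\theta|^2$ on $[-\pi,\pi]^d$. Then
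$$
\ln\frac{Z_N^{(q)}}{Z_N^{(0)}}=\sum_{\theta\in\frac{2\pi}n\T_n\setminus\{0\}}f_q(\theta),\qquad f_q=-\tfrac12\ln\frac{\det\hat a^q}{\det\hat a^0},
$$
and $|\partial_q^j\partial_\theta^\alpha f_q(\theta)|\leq C_{j,\alpha}|\theta|^{-|\alpha|}$. Let $g(q)$ be the mean of $f_q$ over $[-\pi,\pi]^d$. It is smooth in $q$. To compare the sum with $n^dg(q)$, use a smooth dyadic partition of unity. The region $|\theta|\leq C/n$ contributes a bounded error. By Poisson summation and $d+1$ integrations by parts, the piece with $|\theta|\approx2^j/n$ contributes an error of at most $C2^{jd}2^{-j(d+1)}$. The total error is therefore bounded, and we can take $\hat P(K)=e_0+g(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
For $X\subset T_N$ define
$$
K^N(X)=\sum_{\substack{X_1,X_2\subset T_N\\X_1\cup(X_2+S)=X}}\ \prod_{x\in X_1}\cK(D\eta(x))\prod_{x\in X_2}J_x(\eta).
$$
Expanding the product in the definition of $\cZ_N$ gives $\sum_XK^N(X)$. Each set $x+S$ is connected, so $K^N$ factorises over connected components. It is translation invariant, and $K^N(X)$ depends only on the edges in $X^*$. If $X$ is $N$-small, then a translate of $S$ lies in $X$ on the torus exactly when one of its lifts lies in $X$ in $\Z^d$. Hence $K=(K^N)_N$ is compatible, and $\cZ_N(\cK,J)=\hat\cZ_N(K)$.

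There is $C_0\geq h^3$, independent of $S$, such that
$$
|\cK(D\eta(x))|_\eta\leq C_0\|\cK\|_\zeta\,v^{\{x\}}(\eta),\qquad|J_x|_\eta\leq C_0\|J\|_S.
$$
Let $\epsilon=C_0\epsilon_0\leq1$, and let $\cK$ and $J$ be complex valued with $\|\cK\|_\zeta<\epsilon_0$ and $\|J\|_S<\epsilon_0^{|S|}$. Then $|J_x|_\eta\leq\epsilon^{|S|}$. In the sum defining $K^N(X)$ both $X_1$ and $X_2$ are subsets of $X$, and $|X|\leq|X_1|+|S||X_2|$. Consequently
$$
|K^N(X)|_\eta\leq\sum_{X_1,X_2}\epsilon^{|X_1|+|S||X_2|}\,v^{X_1}(\eta)\leq(4\epsilon)^{|X|}v^X(\eta).
$$
Choose $\epsilon_0$ so that $8\Theta C_0\epsilon_0<\min\{1,\epsilon_2\}$. This choice does not depend on $S$, and it gives $\|K\|_{\mathbf F}<\epsilon_2$. By the observation before Lemma~\ref{lem:initial}, the map $(\cK,J)\mapsto K\in\mathbf F$ is smooth.

Now put $P_S(\cK,J)=\hat P(K)$ and apply Proposition~\ref{prop:pressure}. For $J=0$ the activity $K$ does not depend on $S$. By continuity at $0$, the function $P$ and its first two derivatives are bounded after a further decrease of $\epsilon_0$.
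\end{proof}

\section{Comparison of boundary conditions}\label{sec:bc}

This section uses only \eqref{eq:normal} and \eqref{eq:subg}. Constants may depend on $\beta$, on the deformation and on the observable.

We will often regard $\bar\Lambda_n=\{1-R_0,\dots,n\}^d$ as a fundamental domain of $\T_{n+R_0}$. If $\varphi$ vanishes outside $\Lambda_n$, then $\varphi$ and the periodic extension of its restriction to $\bar\Lambda_n$ have the same extended gradient at all points of $\bar\Lambda_n$.

\subsection{Proof of Proposition~\ref{prop:limit}}

\emph{Step 1: A priori bounds.} On the torus,
$$
\sum_x\cU(\bar G+D\varphi(x))\geq\omega n^d|G|^2+\omega\sum_x|\nabla\varphi(x)|^2.
$$
Keeping only the edges of a spanning tree gives
$$
Z_n(G,0)\leq e^{-\beta\omega n^d|G|^2}\Big(\frac\pi{\beta\omega}\Big)^{m(n^d-1)/2},
$$
which yields \eqref{eq:coercive} once the limit is known to exist. Keeping the edges $\{x-e_1,x\}$, $x\in\Lambda_n$, gives in the same way
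\begin{equation}\label{eq:Zupper}
Z_{\Lambda_n}(\psi)\leq e^{Cn^d}\quad\text{for all }\psi.
\end{equation}
Restricting the integrals to values in $[0,1)^m$ gives lower bounds. So $p_n(G,O)$ and $p_n^M(G,O)$ are bounded, both at $\beta$ and at $\beta/2$. By Jensen's inequality, the mean of $\frac\beta2\sum_x\cU(\bar G+D\varphi(x))$ is at most the logarithm of the ratio of the partition functions at $\beta/2$ and $\beta$. Hence
\begin{equation}\label{eq:second}
\E\sum_x|D\varphi(x)|^2\leq Cn^d
\end{equation}
under the probability measures associated with $Z_n(G,O)$ and $Z_n^\infty(G,O)$. On the torus, translation invariance gives $\E|D\varphi(0)|^2\leq C$.

\emph{Step 2: From Dirichlet to periodic conditions.} By \eqref{eq:second}, the fields with $\sum_x|D\varphi(x)|^2\leq Cn^d$ contribute at least half of $Z_n^\infty(G,O)$. Regard such a field as a field on $\T_{n+R_0}$, and fix $\sigma>0$. At each point $y$ of the torus outside $\Lambda_n$ replace the value $0$ by an arbitrary value in $[0,s_y)^m$, where
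$$
s_y=\exp\Big(-\sigma\sum_{x:\,y\in x+A}|D\varphi(x)|^2\Big).
$$
These operations affect at most $Cn^{d-1}$ of the terms $V_x$. By \eqref{eq:subg}, each of them changes by at most $C_\sigma$. Also $\prod_ys_y^m\geq e^{-C\sigma n^d}$. Therefore
$$
Z_{n+R_0}(G,O)\geq\tfrac12e^{-C\sigma n^d-C_\sigma n^{d-1}}Z_n^\infty(G,O).
$$
As $\sigma$ is arbitrary,
\begin{equation}\label{eq:DP}
p_n^\infty(G,O)\leq p_{n+R_0}(G,O)+o(1).
\end{equation}

\emph{Step 3: From periodic to Dirichlet conditions.} We show that for every large $\ell$ there is $M<\infty$ with
\begin{equation}\label{eq:PD}
\liminf_np_n^M(G,O)\geq p_\ell(G,O)-C\ell^{-1}\ln\ell.
\end{equation}
We will glue independent torus configurations that nearly agree along the seams.

Let $\Delta=\{x\in\Lambda_\ell:x+A\not\subset\Lambda_\ell\}$. Let $\Gamma\subset\T_\ell$ consist of the points with some coordinate in $\{1-R_0,\dots,R_0\}$. This set is connected, it contains $0$ and the image of $\Delta+A$, and $|\Gamma|\leq C\ell^{d-1}$. Probabilities now refer to the measure associated with $Z_\ell(G,O)$.

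With probability at least $\frac12$ we have $\sum_{x\in\Gamma}|D\varphi(x)|^2\leq C\ell^{d-1}$, and then $|\varphi|\leq C\ell^{d-1}$ on $\Gamma$. On this event the integer part of $\varphi|_\Gamma$ takes at most $\exp(C\ell^{d-1}\ln\ell)$ values. So there is $\xi:\Gamma\to\Z^m$ such that
$$
\sum_{x\in\Delta}|D\xi(x)|^2\leq C\ell^{d-1}
$$
and $\varphi|_\Gamma$ lies in the cube $\xi+[0,1)^{m|\Gamma|}$ with probability at least $\exp(-C\ell^{d-1}\ln\ell)$. Divide each of the $m$ unit intervals belonging to $y\in\Gamma$ into
$$
\Big\lceil\exp\Big(\sum_{x\in\Delta:\,y\in x+A}|D\xi(x)|^2\Big)\Big\rceil
$$
equal parts. This cuts the cube into at most $e^{C\ell^{d-1}}$ boxes. One of them, say $\mathcal C$, has probability at least $\exp(-C\ell^{d-1}\ln\ell)$. By \eqref{eq:subg}, for each $x\in\Delta$ the function $\cU(\bar G+D\varphi(x))$ has Lipschitz constant at most $Ce^{|D\xi(x)|^2}$ on the cube. Its oscillation on $\mathcal C$ is thus at most $C$. Choose $M$ so large that the event
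$$
\mathcal A=\{\varphi|_\Gamma\in\mathcal C,\ |\varphi|_\infty\leq M\}
$$
has at least half the probability of $\{\varphi|_\Gamma\in\mathcal C\}$.

Place $\lfloor n/\ell\rfloor^d$ translates of $\Lambda_\ell$ by vectors of $\ell\Z^d$ in $\Lambda_n$. On the $j$-th translate use a configuration $\varphi^j\in\mathcal A$, and on the rest of $\Lambda_n$ use values in $[0,1]^m$. Suppose that the $j$-th translate is surrounded by other translates, and compare its terms $V_x$ with those of $\varphi^j$ on the torus.
\begin{itemize}
\item The potential terms outside the translate of $\Delta$ are equal.
\item In the translate of $\Delta$, the values on $x+A$ come from several configurations. Since $\mathcal C$ is a product of intervals, they are still the values of an element of $\mathcal C$. So the potential terms differ by at most $C$.
\item The bounded terms $O_x$ differ at no more than $C\ell^{d-1}$ sites.
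\end{itemize}
All remaining terms add up to at most $C_{\ell,M}n^{d-1}$ in absolute value. Integrating over the $\varphi^j$ gives
$$
Z_n^M(G,O)\geq e^{-C_{\ell,M}n^{d-1}}\Big(e^{-C\ell^{d-1}\ln\ell}Z_\ell(G,O)\Big)^{\lfloor n/\ell\rfloor^d},
$$
which proves \eqref{eq:PD}.

\emph{Step 4: Conclusion.} By \eqref{eq:PD} and \eqref{eq:DP},
$$
\limsup_np_n\leq\sup_{M<\infty}\liminf_np_n^M\leq\liminf_np_n^\infty\leq\liminf_np_n,
$$
and $\limsup_np_n^\infty\leq\limsup_np_n$. Hence all these quantities coincide.\qed

\subsection{Proof of Proposition~\ref{prop:var}}

Let $\nu$ be a tempered ergodic Gibbs measure with tilt $G$, and let $\Phi$ be as in \eqref{eq:tempered}. Let $\psi$ have law $\nu$, normalised by $\psi(0)=0$, and put $u=\psi-G$. For small $\varepsilon>0$ define
$$
\partial_\varepsilon=\{x\in\bar\Lambda_n:\dist(x,\Lambda_n^c)\leq2\varepsilon n\},\qquad
\tilde u(y)=\Big(1-\frac{\dist(y,\Lambda_n^c)}{\varepsilon n}\Big)_+u(y).
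$$
Then $\tilde u=u$ outside $\Lambda_n$. For large $n$ we have $|\partial_\varepsilon|\leq C\varepsilon n^d$. Moreover, for $x\in\bar\Lambda_n\setminus\partial_\varepsilon$ and a given cube $S$, the sets $x+A$ and $x+S$ lie in $\Lambda_n$ and $\tilde u$ vanishes on them. Constants may now depend on $\nu$, but not on $\varepsilon$.

\begin{lemma}\label{lem:layer}
$\displaystyle\limsup_{n\to\infty}n^{-d}\,\E\sum_{x\in\partial_\varepsilon}\big[\Phi(3|D\psi(x)|)+\Phi(3|D\tilde u(x)|)\big]\leq C\varepsilon$.
\end{lemma}

\begin{proof}
By the ergodic theorem $u(ke_i)/k$ converges in $L^1$. Shifting by $e_j$ changes $u(ke_i)$ by $\nabla_ju(ke_i)-\nabla_ju(0)$, so the limit is invariant under all shifts. It therefore equals its mean, which is $0$. By stationarity, $\max_{|y|_\infty\leq2n}\E|u(y)|=o(n)$.

For $|y|_\infty\leq2n$ we can bound $|u(y)|$ by a sum of $2dn$ terms $|\nabla u(y_j)|$ with deterministic $y_j$. By convexity,
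$$
\Phi(\lambda|u(y)|/n)\leq\frac1{2dn}\sum_{j=1}^{2dn}\Phi(2d\lambda|\nabla u(y_j)|).
$$
Averages of identically distributed integrable variables are uniformly integrable. Hence, for every $\lambda>0$,
\begin{equation}\label{eq:sublinear}
\max_{|y|_\infty\leq2n}\E\,\Phi(\lambda|u(y)|/n)\to\Phi(0).
\end{equation}
The product rule gives $|\nabla\tilde u(y)|\leq|\nabla u(y)|+\sqrt d\,|u(y)|/(\varepsilon n)$, so
$$
\Phi(3|D\tilde u(x)|)\leq\sum_{y\in x+A}\Big[\Phi(C|\nabla u(y)|)+\Phi\Big(\frac{C|u(y)|}{\varepsilon n}\Big)\Big].
$$
By \eqref{eq:tempered} and \eqref{eq:sublinear}, for large $n$ the mean of the right-hand side is bounded by a constant independent of $\varepsilon$. By \eqref{eq:tempered} the same holds for $\Phi(3|D\psi(x)|)$. Summing over $\partial_\varepsilon$ proves the claim.
\end{proof}

The next lemma contains part (a) of the proposition.

\begin{lemma}\label{lem:typical}
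We have $n^{-d}\ln Z_{\Lambda_n}(\psi)\to p(G,0)$ in $\nu$-probability, and $p(G,O)\geq p(G,0)+\nu(O)$ for every observable $O$.
\end{lemma}

\begin{proof}
\emph{Lower bound.} Let $\varphi$ vanish outside $\Lambda_n$ and satisfy $|\varphi|_\infty\leq M$. Then $G+\varphi+\tilde u$ equals $\psi$ outside $\Lambda_n$. Since $\cU\geq0$,
$$
H_{\Lambda_n}(G+\varphi+\tilde u)\leq H_{\Lambda_n}(G+\varphi)+\sum_{x\in\partial_\varepsilon}\big[C_M+\Phi(3|D\tilde u(x)|)\big].
$$
Translation by $\tilde u$ preserves Lebesgue measure, so
$$
\ln Z_{\Lambda_n}(\psi)\geq\ln Z_n^M(G,0)-\beta\sum_{x\in\partial_\varepsilon}\big[C_M+\Phi(3|D\tilde u(x)|)\big].
$$
Let $n\to\infty$, then $\varepsilon\to0$, and then $M\to\infty$. Lemma~\ref{lem:layer} and Proposition~\ref{prop:limit} give
\begin{equation}\label{eq:lower}
\E\big(p(G,0)-n^{-d}\ln Z_{\Lambda_n}(\psi)\big)_+\to0.
\end{equation}

\emph{Upper bound.} Let $\mathcal E$ be the set of fields $\psi'$ with
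$$
\sum_{x\in\partial_\varepsilon}\Phi(3|D\psi'(x)|)\leq\sqrt\varepsilon\,n^d,\qquad
\sum_{x\in\bar\Lambda_n\setminus\partial_\varepsilon}O_x(\psi')\geq(\nu(O)-\sqrt\varepsilon)\,n^d.
$$
For small $\varepsilon$ and large $n$, Lemma~\ref{lem:layer} and the ergodic theorem give $\nu(\mathcal E^c)\leq C\sqrt\varepsilon$. By the Gibbs property and Markov's inequality, with probability at least $1-C\sqrt\varepsilon$ the field $\psi$ satisfies
$$
\gamma_{\Lambda_n}^\psi(\mathcal E)\geq\tfrac12\quad\text{and}\quad\sum_{x\in\partial_\varepsilon}\Phi(3|D\tilde u(x)|)\leq\sqrt\varepsilon\,n^d.
$$
Fix such a $\psi$, and with it $\tilde u$. If $\psi'\in\mathcal E$ equals $\psi$ outside $\Lambda_n$, then $\psi'-\tilde u-G$ vanishes there. Let $\varphi$ be a field on $\T_{n+R_0}$ that equals $\psi'-\tilde u-G$ on $\Lambda_n$ and takes arbitrary values in $[0,1)^m$ elsewhere. For $x\in\bar\Lambda_n\setminus\partial_\varepsilon$ we have $V_x(\varphi)=\beta\,\cU(D\psi'(x))-O_x(\psi')$. For $x\in\partial_\varepsilon$,
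$$
V_x(\varphi)\leq\beta\Phi(3|D\psi'(x)|)+\beta\Phi(3|D\tilde u(x)|)+C.
$$
Thus $\sum_xV_x(\varphi)\leq\beta H_{\Lambda_n}(\psi')-(\nu(O)-C\sqrt\varepsilon)n^d$. Integrating over $\psi'$ and the remaining values, we obtain
\begin{equation}\label{eq:upper}
Z_{n+R_0}(G,O)\geq\tfrac12Z_{\Lambda_n}(\psi)\,e^{(\nu(O)-C\sqrt\varepsilon)n^d}
\end{equation}
with probability at least $1-C\sqrt\varepsilon$.

For $O=0$, the bounds \eqref{eq:lower} and \eqref{eq:upper} give the convergence in probability. For general $O$ they give $p(G,O)\geq p(G,0)+\nu(O)-C\sqrt\varepsilon$, and we let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:var}(b)]
The limit $\gamma$ is shift-invariant. It has tilt $F$ because the second moments are bounded. By dominated convergence, $Z_\Lambda(\psi)$ and $\gamma_\Lambda^\psi(O)$ are continuous local functions of $\psi$. For fixed $\Lambda$ and $O$ and large $n$ we have $\gamma_n^F(O)=\int\gamma^\psi_\Lambda(O)\,\gamma_n^F(\de\psi)$. This identity passes to the limit, so $\gamma$ is a Gibbs measure.

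Let $n=k(\ell+R_0)$, and consider the $k^d$ translates $\Lambda^j$ of $\Lambda_\ell$ by $(\ell+R_0)\Z^d$ in $\T_n$. The sets $\bar\Lambda^j$ tile the torus. The complement $\Gamma$ of $\bigcup_j\Lambda^j$ is connected, contains $0$, and has at most $Ck^d\ell^{d-1}$ points. The function $H_{\Lambda^j}$ depends only on the field in $\Lambda^j\cup\Gamma$. Under the measure associated with $Z_n(F,0)$, the field $\varphi|_\Gamma$ therefore has density $Z_n(F,0)^{-1}\prod_jZ_{\Lambda^j}(F+\varphi)$. If $\tau$ is a spanning tree of $\Gamma$, it follows that
$$
\E\Big[\prod_jZ_{\Lambda^j}(F+\varphi)^{-1}\prod_{\{x,y\}\in\tau}e^{-\pi|\varphi(x)-\varphi(y)|^2}\Big]=\frac1{Z_n(F,0)}.
$$
Jensen's inequality, translation invariance and the second moment bound yield
$$
\gamma_n^F(-\ln Z_{\Lambda_\ell})\leq-(\ell+R_0)^dp_n(F,0)+C\ell^{d-1}.
$$
The function $-\ln Z_{\Lambda_\ell}$ is continuous, and it is bounded below by \eqref{eq:Zupper}. Letting $k\to\infty$ and then $\ell\to\infty$ gives
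$$
\limsup_{\ell\to\infty}\ell^{-d}\gamma(-\ln Z_{\Lambda_\ell})\leq-p(F,0).
$$
On the other hand, Lemma~\ref{lem:typical} applies to $\Pi$-almost every $\nu$. With \eqref{eq:Zupper} and two applications of Fatou's lemma,
$$
\liminf_{\ell\to\infty}\ell^{-d}\gamma(-\ln Z_{\Lambda_\ell})\geq\int\liminf_{\ell\to\infty}\ell^{-d}\nu(-\ln Z_{\Lambda_\ell})\,\Pi(\de\nu)\geq-\int p(G_\nu,0)\,\Pi(\de\nu).
$$
The last two displays prove the claim.
\end{proof}

\begin{thebibliography}{CDKM06}

\bibitem[ABKM]{ABKM} S.~Adams, S.~Buchholz, R.~Koteck\'y and S.~M\"uller. Cauchy--Born rule from microscopic models with non-convex potentials. arXiv:1910.13564. Statements are numbered as in the version cited in \cite{Hil20a}.

\bibitem[AK]{AK} S.~Adams and A.~Koller. Characterising the infinite volume scaling limit of gradient models with non-convex energy. arXiv:2306.12226.

\bibitem[AKM16]{AKM16} S.~Adams, R.~Koteck\'y and S.~M\"uller. Strict convexity of the surface tension for non-convex potentials. arXiv:1606.09541.

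\bibitem[BCS26]{BCS26} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field. arXiv:2608.14526.

\bibitem[BK07]{BK07} M.~Biskup and R.~Koteck\'y. Phase coexistence of gradient Gibbs states. \emph{Probab. Theory Related Fields} 139, 2007.

\bibitem[BS11]{BS11} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.} 39, 2011.

\bibitem[BS15]{BS15} D.~C.~Brydges and G.~Slade. A renormalisation group method. V. A single renormalisation group step. \emph{J. Stat. Phys.} 159, 2015.

\bibitem[Buc18]{Buc18} S.~Buchholz. Finite range decomposition for Gaussian measures with improved regularity. \emph{J. Funct. Anal.} 275, 2018.

\bibitem[CD12]{CD12} C.~Cotar and J.-D.~Deuschel. Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 48, 2012.

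\bibitem[CDKM06]{CDKM06} S.~Conti, G.~Dolzmann, B.~Kirchheim and S.~M\"uller. Sufficient conditions for the validity of the Cauchy--Born rule close to $\SO(n)$. \emph{J. Eur. Math. Soc.} 8, 2006.

\bibitem[DNV19]{DNV19} J.-D.~Deuschel, T.~Nishikawa and Y.~Vignaud. Hydrodynamic limit for the Ginzburg--Landau $\nabla\phi$ interface model with non-convex potential. \emph{Stochastic Process. Appl.} 129, 2019.

\bibitem[FS97]{FS97} T.~Funaki and H.~Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185, 1997.

\bibitem[Geo11]{Geo} H.-O.~Georgii. \emph{Gibbs Measures and Phase Transitions}. Second edition, de Gruyter, 2011.

\bibitem[Hil20a]{Hil20a} S.~Hilger. Scaling limit and strict convexity of free energy for gradient models with non-convex potential. arXiv:2005.12973.

\bibitem[Hil20b]{Hil20b} S.~Hilger. Decay of covariance for gradient models with non-convex potential. arXiv:2007.10869.

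\bibitem[KL14]{KL14} R.~Koteck\'y and S.~Luckhaus. Nonlinear elastic free energies and gradient Young--Gibbs measures. \emph{Comm. Math. Phys.} 326, 2014.

\bibitem[She05]{She05} S.~Sheffield. \emph{Random Surfaces}. Ast\'erisque 304, 2005.

\end{thebibliography}

\end{document}
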